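\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{The nonlinear Maslov index and exotic contact balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge2$ we find a continuum of pairwise non-contactomorphic tight contact structures on $\R^{2n+1}$, all of them open subsets of the standard one. We also classify the prequantized balls $B^{2n}_R\times S^1$ up to abstract contactomorphism in all dimensions, along with the non-resonant prequantized ellipsoids. Both results come from the generating functions behind Givental's nonlinear Maslov index, and from the fact that the discriminant points of an isotopy supported in an open set do not depend on how that set is embedded.
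\end{abstract}

\section{Introduction and results}

\subsection{Contact structures on Euclidean space}

Let $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, and give $\R^{2n+1}=\C^n\times\R$ the standard contact structure $\ker(dt+\lambda)$. A contact structure on $\R^{2n+1}$ is \textbf{exotic} if it is not contactomorphic to the standard one. We call it \textbf{small} if it is contactomorphic to an open subset of the standard one. Small structures are tight \cite{BEM}. Throughout the paper no condition at infinity is imposed on a contactomorphism between open manifolds.

In dimension three the picture is complete. Eliashberg \cite{Eli93} proved that $\R^3$ carries only countably many contact structures, and that the standard one is the only tight one. In higher dimensions, open sets that are star-shaped for the contact dilation are standard \cite{CKS}, while Fauteux-Chapleau and Helfer \cite{FH} found infinitely many exotic tight structures using contact homology of convex open manifolds. This leaves the questions of whether there are uncountably many tight structures, and whether an open ball inside the standard space can be exotic. To our knowledge both were open. Our main result answers them together.

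Let $n\ge2$ and $p=\frac1{\sqrt2}(1,1)\in S^3\subset\C^2$. For $c>0$ consider the following open subset of the standard contact sphere:
\begin{equation}\label{e:W}
W_c=\big\{(z,w)\in S^{2n+1}\subset\C^2\times\C^{n-1}\ \big|\ |z|^2>c|w|^2,\ z\notin\R_{>0}\,p\big\}.
\end{equation}
The map $(z,w)\mapsto(z/|z|,w/|z|)$ identifies $W_c$ with the product of $S^3\setminus\{p\}$ and an open ball, so $W_c$ is diffeomorphic to $\R^{2n+1}$. It is small, because the complement of a point in $S^{2n+1}$ is the standard $\R^{2n+1}$ \cite[Proposition 2.1.8]{Gei}.

\begin{thm}\label{t:main}
Let $n\ge2$. The contact manifolds $W_c$ with $c\ge6$ are exotic and pairwise non-contactomorphic. In particular $\R^{2n+1}$ carries a continuum of different small, and hence tight, contact structures.
\end{thm}

The standard $\R^{2n+1}$ embeds into any Darboux chart. So every contact manifold of dimension at least five contains a continuum of different open balls, and each $W_c$ embeds into every other. Theorem~\ref{t:main} is proved in Section~\ref{s:main}.

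\subsection{Prequantized balls and ellipsoids}

Let $S^1=\R/\Z$. For $c=(c_1,\dots,c_n)\in[0,\infty)^n$ put
$$
U(c)=\Big\{(z,t)\in\C^n\times S^1\ \Big|\ \sum c_j\pi|z_j|^2<1\Big\}
$$
with the contact form $dt+\lambda$. When every $c_j$ equals $1/R$, where $0<R\le\infty$, this is the \textbf{prequantized ball} $B^{2n}_R\times S^1$.

Eliashberg--Kim--Polterovich \cite[Proposition 1.24]{EKP} observed that two prequantized balls are contactomorphic if $1/R-1/R'$ is an integer. For $n=1$ the converse is a theorem of Eliashberg \cite{Eli91}. For $n\ge2$ the non-squeezing theorems \cite{Chi,EKP,Fra,San} concern contactomorphisms of the ambient space, and do not address the abstract classification. We prove the converse in all dimensions.

\begin{thm}\label{t:balls}
The manifolds $B^{2n}_R\times S^1$ and $B^{2n}_{R'}\times S^1$ are contactomorphic if and only if $1/R-1/R'\in\Z$.
\end{thm}

Write $\{x\}$ for the fractional part of $x$. Call $c$ \textbf{resonant} if $c_i+c_j\in\Z$ and $2c_i\notin\Z$ for some $i,j$. Balls are not resonant, so Theorem~\ref{t:balls} is a special case of the next statement, which we prove in Section~\ref{s:ell}.

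\begin{thm}\label{t:ell}
Let $c,c'\in[0,\infty)^n$.
\begin{enumerate}
\item If $U(c)$ and $U(c')$ are contactomorphic, then $\sum_j\{\ell c_j\}=\sum_j\{\ell c_j'\}$ for all $\ell\ge1$.
\item If $c$ is not resonant, then $U(c)$ and $U(c')$ are contactomorphic if and only if $c'$ is a permutation of $c$ modulo $\Z^n$.
\end{enumerate}
\end{thm}

We do not classify the resonant ellipsoids. For example, (i) does not separate $U(\theta,1-\theta)$ from $U(\theta',1-\theta')$ when $\theta,\theta'\in(0,1)$ are irrational.

\subsection{An invariance theorem for open subsets of the sphere}

\subsubsection{Homogeneous Hamiltonians and indices}

The symplectization of $S^{2d-1}$ is $\C^d\setminus0$, and that of an open set $W\subset S^{2d-1}$ is the cone $CW$ over it. By a \textbf{homogeneous} function we mean a smooth function on such a cone with $H(\rho x)=\rho^2H(x)$ for $\rho>0$. Its flow $\phi^t_H$ is generated by $X_H=i\nabla H$ and is the lift of a contact flow. For instance $\pi|x|^2$ generates $e^{2\pi it}$. Fixed rays of $\phi^1_H$ on which it is the identity are the \textbf{discriminant points} of the underlying contactomorphism.

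For a path $\Psi$ in $\Sp(2d)$ starting at the identity, let $\nu(\Psi)$ be the dimension of the fixed space of its endpoint, and set $\mu(\Psi)=\mu_{RS}(\Psi)-\frac12\nu(\Psi)$, where $\mu_{RS}$ is the Robbin--Salamon index \cite{RS}. This is the lower semicontinuous Conley--Zehnder index. We use the following standard properties.
\begin{enumerate}
\item It is invariant under conjugation and under homotopies with fixed endpoints, and is additive under direct sums. Multiplication by a loop of Maslov degree $m$ adds $2m$.
\item It vanishes on hyperbolic linear flows, and on $\C$ one has
\begin{equation}\label{e:rot}
\mu\big(\{e^{2\pi i\theta t}\}_{t\in[0,1]}\big)=2\lceil\theta\rceil-1.
\end{equation}
In particular the constant path in $\Sp(2d)$ has index $-d$.
\item It is lower semicontinuous, and is nondecreasing in the quadratic Hamiltonian that generates the path.
\end{enumerate}

A \textbf{closed orbit} of a homogeneous function $g$ is a pair $(x,T)$ with $g(x)\ge0$, $T\ge0$ and $\phi^T_g(x)=x$. Its \textbf{index} is that of the path $\{d\phi_g^t(x)\}_{t\in[0,T]}$. The orbit is \textbf{nondegenerate} if $X_g(x)\ne0$ and this path has $\nu=2$. It is \textbf{deep} if its index is less than $-d$. Orbits of period zero are not deep.

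\subsubsection{Exhaustions and their types}

\begin{defin}
An \textbf{exhaustion} of an open set $W\subset S^{2d-1}$ is a smooth family $g_\eps$, $0<\eps\le\eps_0$, of homogeneous functions on $CW$ such that each $\{g_\eps\ge0\}$ is the cone over a compact subset of $W$, one has $\partial_\eps g_\eps\le0$ on $\{g_\eps>0\}$, and the sets $\{g_\eps>0\}$ cover $CW$.
\end{defin}

\begin{defin}\label{d:type}
Let $D=(D_1,D_2,\dots)$ be integers with $D_\ell\le D_{\ell-1}-7$ for all $\ell\ge1$, where $D_0=-d$. An exhaustion has \textbf{type $D$} if for each $s>0$ the following holds for all sufficiently small $\eps$.
\begin{enumerate}
\item Every deep closed orbit of $g_\eps$ of period at most $s$ is nondegenerate, lies in $\{g_\eps>0\}$, and has index $D_\ell$ or $D_\ell+2$ for some $\ell\ge1$.
\item Among these, the orbits of index $D_\ell$ have period $\ell$. For each $\ell\le s$ they form the cone over a single closed trajectory.
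\end{enumerate}
It has \textbf{type $\emptyset$} if for each $s$ and all sufficiently small $\eps$ there is no deep closed orbit of period at most $s$.
\end{defin}

\begin{thm}\label{t:inv}
If two exhaustions of the same open subset of $S^{2d-1}$ both have a type, then their types are equal.
\end{thm}

Theorem~\ref{t:inv} is proved in Section~\ref{s:inv}. It applies to abstract contactomorphisms for the following reason. A coorientation preserving contactomorphism $W\to W'$ lifts to a homogeneous symplectomorphism $\Phi\colon CW\to CW'$. This carries exhaustions to exhaustions and closed orbits to closed orbits, preserving periods and nondegeneracy. By property (i), along a closed orbit $\gamma$ we have
\begin{equation}\label{e:shift}
\mu(\Phi\gamma)=\mu(\gamma)+2\deg(d\Phi\circ\gamma),
\end{equation}
where $\deg$ is the Maslov degree of a loop in $\Sp(2d)$.

\subsubsection{Related work}

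Our setting is close to that of Borman and Zapolsky \cite{BZ}. They restrict Givental's nonlinear Maslov index \cite{Giv} from $\RP^{2n+1}$ to an embedded copy of $B^{2n}_R\times S^1$, and so learn about the contactomorphism group of this open manifold. They also prove a vanishing property for isotopies with displaceable support, by finding a path that avoids the discriminant. Our argument similarly controls an ambient invariant through the discriminant points inside the support. We do not need their reduction theorem. We work on the sphere, which has no monotone quasi-morphism, so we keep the whole homology of Givental's sublevel sets instead of their cohomological index.

Homologies of contact domains, computed in a fixed ambient manifold, were introduced by Eliashberg--Kim--Polterovich \cite{EKP}, Sandon \cite{San} and Uljarevi\'c \cite{Ulj}. The groups we use are close in spirit to the last of these. The new point is that gaps in the sequence of indices make part of such a homology independent of the embedding. Our analysis of the orbits near the puncture in Section~\ref{s:main} follows the pattern of Cieliebak's work on subcritical handles \cite{Cie}. The size of a tubular neighborhood, which the parameter $c$ in \eqref{e:W} records, was studied as an embedding invariant by Niederkr\"uger--Presas \cite{NP}.

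\section{Proof of the main theorem}\label{s:main}

In Section~\ref{s:build} we construct an exhaustion of $W_c$, and in Section~\ref{s:orbits} we find its type. Section~\ref{s:apply} deduces Theorem~\ref{t:main}. We write $k=n-1\ge1$, so that $d=k+2$.

\subsection{Constructing the exhaustion}\label{s:build}

On $\C^2$ let
$$
q_\eps(z)=\pi|z_1|^2+(1-\eps)\pi|z_2|^2.
$$
By Darboux's theorem there are charts $(t,\xi)\in\R\times\C$ on $S^3$, centered at $p$, in which the contact form $\lambda/q_\eps$ equals $dt+\lambda(\xi)$. We take them to be of fixed size and smooth in $\eps\in[0,\eps_0]$. On the cone over the chart put
$$
b=q_\eps,\qquad\zeta=\sqrt b\,\xi,\qquad a=\pi|\zeta|^2.
$$
Then $\lambda=b\,dt+\lambda(\zeta)$, and the flow of $q_\eps$ is translation in $t$. The function $u_\eps=t^2+a/b$ descends to the chart in $S^3$ and has a nondegenerate minimum $0$ at $p$.

Fix a smooth function $P\colon[0,\infty)\to\R$ with
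$$
P(0)<0,\qquad P''<0\text{ on }[0,1),\qquad P=1\text{ on }[1,\infty).
$$
Note that $P'>0$ on $[0,1)$. Set $\delta=\eps^4$. Let $h_\eps=q_\eps P(u_\eps/\delta)$ over the chart and $h_\eps=q_\eps$ elsewhere, and define
\begin{equation}\label{e:g}
g_\eps(z,w)=h_\eps(z)-(c+\eps)\pi|w|^2.
\end{equation}

\begin{lemma}
For small $\eps_0$ the family \eqref{e:g} is an exhaustion of $W_c$.
\end{lemma}

\begin{proof}
On $\{g_\eps\ge0\}$ we have $(c+\eps)|w|^2\le|z|^2$, and $z/|z|$ avoids a neighborhood of $p$ since $P(0)<0$. This gives compactness. The functions $g_\eps$ converge pointwise on $CW_c$ to the positive function $\pi(|z|^2-c|w|^2)$, so the sets $\{g_\eps>0\}$ cover.

The minimum of $u_\eps$ is nondegenerate, so $|\partial_\eps u_\eps|\le Cu_\eps$ for a constant $C$. Hence
$$
\partial_\eps(u_\eps/\delta)\le(C-4/\eps)\,u_\eps/\delta\le0
$$
for small $\eps$. On $\{g_\eps>0\}$ we have $P>0$. As $P'\ge0$ and $\partial_\eps q_\eps\le0$, it follows that $\partial_\eps g_\eps\le0$ there.
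\end{proof}

\subsection{The closed orbits}\label{s:orbits}

Let $V=\{u_\eps\le\delta\}\subset S^3$. It lies within distance $O(\eps^2)$ of $p$, and $h_\eps=q_\eps$ outside the cone over $V$.

\begin{lemma}\label{l:h}
Fix $s>0$ and let $\eps$ be sufficiently small. Every closed orbit of $h_\eps$ with period $0<T\le s$ is of one of the following kinds.
\begin{enumerate}
\item It is an orbit of $q_\eps$ on the first axis with $T=\ell$, or on the second axis with $T=\ell/(1-\eps)$, for an integer $\ell\ge1$.
\item It lies over $V$ and has index $2j-1$ and period $T=C_0\,j\delta$, for an integer $j\ge1$. Here $C_0>0$ depends only on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the orbit cannot meet both $V$ and its complement. Each line parallel to the $t$-axis meets $V$ in an interval, so a trajectory that leaves $V$ must leave the chart before it returns. Such an excursion lasts a time $T'\in[t_0,s]$, where $t_0>0$ is independent of $\eps$, and it follows the unitary flow of $q_\eps$. Therefore $(e^{2\pi iT'},e^{2\pi i(1-\eps)T'})$ moves $p$ by $O(\eps^2)$. Both coordinates of $p$ are nonzero, so $\eps T'$ is within $O(\eps^2)$ of an integer. This is impossible for small $\eps$, since $\eps t_0\le\eps T'\le\frac12$.

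An orbit disjoint from $V$ is an orbit of $q_\eps$. As $0<\eps T<1$, the numbers $T$ and $(1-\eps)T$ are not both integers, so the orbit is as in (i).

Now consider an orbit over $V$, where
$$
h_\eps=bP(y),\qquad y=(t^2+a/b)/\delta.
$$
The function $a$ is conserved. For fixed $a$, the pair $(t,b)$ follows the Hamiltonian flow given by this formula on the half-plane $\R\times(0,\infty)$. We have
$$
\partial_th_\eps=2btP'(y)/\delta,\qquad\partial_bh_\eps=P(y)-\frac a{b\delta}P'(y).
$$
At a critical point $P'(y)\ne0$, since otherwise $\partial_bh_\eps=1$. So $t=0$ and $P(y)=yP'(y)$. The function $P-yP'$ increases strictly from $P(0)<0$ to $1$ on $[0,1]$, so it has exactly one zero $y_0\in(0,1)$. Thus there is no critical point if $a=0$, and exactly one if $a>0$. That point is a saddle, because
$$
\partial_t^2h_\eps=2bP'(y_0)/\delta>0,\qquad\partial_t\partial_bh_\eps=0,\qquad\partial_b^2h_\eps=y_0^2P''(y_0)/b<0.
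$$
A nonconstant periodic trajectory in a half-plane encloses critical points of total index $+1$, so there is none.

Hence our orbit sits at the saddle, and $\zeta$ rotates with frequency $\omega=\partial_ah_\eps=P'(y_0)/\delta$. Its period is $j/\omega$ for some $j\ge1$, which gives $C_0=1/P'(y_0)$.

The linearized flow is the product of the rotation of $\zeta$, a loop of degree $j$, with the linearized flow of $h_\eps-\omega a$ at a critical point. Let $\theta\in\R/\Z$ be the angle of $\zeta$, and let $\Delta$ denote deviations from the critical point. In the symplectic coordinates
$$
\Big(t,\ \Delta b-\frac{\Delta a}{y_0\delta}\Big),\qquad\Big(\Delta\theta+\frac t{y_0\delta},\ \Delta a\Big)
$$
the Hessian of $h_\eps-\omega a$ is indefinite on the first plane and does not involve the second. Its flow therefore has index $0-1$. The cone over the chart is contractible, so by \eqref{e:shift} the index $2j-1$ found in the chart is also the index in $\C^2$.
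\end{proof}

\begin{lemma}\label{l:typeW}
For $c\ge6$ the exhaustion \eqref{e:g} has type
$$
D_\ell=4\ell-d-2k\fl{\ell c}.
$$
\end{lemma}

\begin{proof}
We have $D_{\ell-1}-D_\ell\ge2k\fl c-4\ge8$, as Definition~\ref{d:type} requires. The flow of $g_\eps$ is the product of the flow of $h_\eps$ with the rotation $e^{-2\pi i(c+\eps)t}$ of $\C^k$. So a closed orbit of $g_\eps$ with period $0<T\le s$ projects to one of the orbits in Lemma~\ref{l:h}. By \eqref{e:rot} the second factor adds $-k(2\fl{(c+\eps)T}+1)$ to the index.

In case (ii) of Lemma~\ref{l:h} the total index is at least
$$
2j-1-k-2k(c+\eps)C_0j\delta.
$$
For small $\eps$ this exceeds $-d$ for every $j$, so the orbit is not deep.

In case (i), for small $\eps$ the number $(c+\eps)T$ is slightly larger than $\ell c$. It is not an integer, and its integer part is $\fl{\ell c}$. Hence $w=0$, the orbit lies in $\{g_\eps>0\}$, and it is nondegenerate. By \eqref{e:rot} the factor $\C^2$ contributes $(2\ell-1)+(2\ell-1)$ on the first axis and $(2\ell+1)+(2\ell-1)$ on the second. The total indices are $D_\ell$ and $D_\ell+2$. Both axes avoid $V$, so these orbits do occur.
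\end{proof}

\subsection{Applying Theorem~\ref{t:inv} to prove Theorem~\ref{t:main}}\label{s:apply}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Complex conjugation preserves $W_c$ and reverses the coorientation. So it suffices to consider contactomorphisms that preserve the coorientation.

Suppose $W_c$ is contactomorphic to $W_{c'}$. These manifolds are simply connected, so by \eqref{e:shift} the contactomorphism preserves indices. Thus $W_{c'}$ has exhaustions of both of the types given by Lemma~\ref{l:typeW}. Theorem~\ref{t:inv} gives $\fl{\ell c}=\fl{\ell c'}$ for all $\ell$, and hence $c=c'$.

The symplectization of the standard $\R^{2n+1}$ has coordinates $(\zeta,t,b)\in\C^n\times\R\times(0,\infty)$, and it is exhausted by the functions $b-\eps(bt^2+\pi|\zeta|^2)$. For fixed $|\zeta|$ such a function has no critical point in the $(t,b)$ half-plane, so it has no closed orbit of positive period. If $W_c$ were standard it would therefore have an exhaustion of type $\emptyset$, contrary to Theorem~\ref{t:inv} and Lemma~\ref{l:typeW}.
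\end{proof}

\section{Proof of the invariance theorem}\label{s:inv}

\subsection{Preliminary lemmas}

\subsubsection{Givental's sublevel sets}

We recall the generating functions of \cite{Giv,The}, in the cyclic form used in \cite{All}. Let $H$ be homogeneous on $\C^d\setminus0$. Choose an odd $N$ so large that $\|d\phi^t_H-1\|<1$ for $0\le t\le1/N$, and put $\sigma=\phi_H^{1/N}$ and $\sigma(0)=0$. The map $x\mapsto y=\frac12(x+\sigma x)$ is a homeomorphism of $\C^d$ and a diffeomorphism of $\C^d\setminus0$. Since $\sigma$ is symplectic, there is a unique homogeneous function $f$, which extends to a $C^1$ function on $\C^d$, with
$$
\sigma x-x=i\nabla f(y).
$$
For a family $H_r$ one has the Hamilton--Jacobi formula
\begin{equation}\label{e:HJ}
\partial_rf_r(y)=\int_0^{1/N}(\partial_rH_r)(\phi^t_{H_r}x)\,dt.
\end{equation}
For $v=(v_1,\dots,v_N)\in\C^{dN}$, with indices taken modulo $N$, let $y_j=\frac12(v_j+v_{j+1})$. The map $v\mapsto(y_j)$ is invertible because $N$ is odd. Define
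$$
F_H(v)=\sum_jf(y_j)+\frac12\sum_j\ip{v_j,iv_{j+1}},\qquad A(H)=\{v\in S^{2dN-1}\mid F_H(v)\ge0\}.
$$
Each argument below involves a compact family of Hamiltonians, and we use one $N$ for all of them.

\begin{lemma}\label{l:gf}
\begin{enumerate}
\item If $H\le H'$, then $A(H)\subset A(H')$. If $\partial_rH_r>0$, then $\partial_rF_{H_r}>0$ away from the origin.
\item Nonzero critical points of $F_H$ correspond bijectively to fixed points $x\ne0$ of $\phi^1_H$. The function $F_H$ vanishes at them and is smooth near them.
\item At such a point the Hessian of $F_H$ has nullity $\nu(x)$ and has $dN+\mu(x)$ positive eigenvalues. Here $\nu(x)$ and $\mu(x)$ refer to the path $\{d\phi^t_H(x)\}_{t\in[0,1]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{e:HJ}. For (ii), write $y_j=\frac12(x_j+\sigma x_j)$. A direct computation gives
$$
\nabla_{v_j}F_H=i(x_j-\sigma x_{j-1}).
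$$
So critical points are the $N$-periodic orbits of $\sigma$. At a nonzero one every $y_j$ is nonzero, which gives smoothness. The critical value is zero by Euler's identity.

For (iii), the Hessian is obtained by the same recipe from the linear maps $d\sigma(x_j)$, which gives the nullity. Start with $N$ identity maps, for which the form has signature zero, and deform them one after another along the linearized flow. By the Hamilton--Jacobi formula, the crossing forms of the resulting family of quadratic forms are those of the path $d\phi^t_H(x)$. Hence the signature is $2\mu_{RS}$ \cite{RS}, and the number of positive eigenvalues is $dN+\mu_{RS}-\frac12\nu$.
\end{proof}

As a check on signs, take $H=\pi\theta|x|^2$ on $\C$. Then $F_H$ is diagonal in the discrete Fourier basis, with entries that are positive multiples of $\tan(\pi\theta/N)-\tan(\pi m/N)$ for $|m|<N/2$. This agrees with \eqref{e:rot}. In particular, for small $\eta>0$,
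\begin{equation}\label{e:base}
A(\eta|x|^2)\simeq S^{dN+d-1}.
\end{equation}

For a family $H_r$, call $r$ \textbf{regular} if $\phi^1_{H_r}$ has no fixed point in $\C^d\setminus0$. The next lemma describes what happens when the family crosses the discriminant.

\begin{lemma}\label{l:morse}
Let $H_r$ be a smooth family with $\partial_rH_r>0$. Then almost every $r$ is regular. If $r_0<r_1$ are regular, then up to homotopy $A(H_{r_1})$ is obtained from $A(H_{r_0})$ by successively attaching finitely many cells. Each has dimension $dN+j$, where
$$
\mu(x)\le j\le\mu(x)+\nu(x)-1
$$
for a fixed point $x$ of some $\phi^1_{H_r}$ with $r_0<r<r_1$. If these fixed points include a nondegenerate closed orbit of index $\mu$, we may arrange that its contribution is instead a single disc bundle of rank $dN+\mu$ over a circle.
\end{lemma}

\begin{proof}
Define $\tau(v)$ on the unit sphere by $F_{H_{\tau(v)}}(v)=0$, wherever this has a solution. By Lemma~\ref{l:gf}(i), $\tau$ is a $C^1$ function, and
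$$
A(H_r)=A(H_{r_0})\cup\{r_0\le\tau\le r\}.
$$
By Euler's identity, the critical points of $\tau$ at level $r$ are the unit critical points of $F_{H_r}$. Near them $\tau$ is smooth, so Sard's theorem gives the first claim.

At such a point the Hessian of $\tau$ is a negative multiple of that of $F_{H_r}$ restricted to the sphere, and the radial direction is null for the latter. So $\tau$ has Morse index $dN+\mu(x)$ and nullity $\nu(x)-1$. A nondegenerate closed orbit thus gives a Morse--Bott circle.

Smooth $\tau$ away from its critical set without creating critical points. Then make a $C^2$-small perturbation near the critical set, leaving any chosen Morse--Bott circle untouched, so that all other critical points become nondegenerate (compare \cite{MP}). The index of a new critical point lies between the index and the index plus nullity of a nearby old one. Morse--Bott theory now gives the lemma.
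\end{proof}

\subsubsection{Hamiltonians associated with an exhaustion}

Let $g_\eps$ be an exhaustion of $W$ that has a type. Call $(s,\eps)$ \textbf{good} if the conclusion of Definition~\ref{d:type} holds for this $s$ and for all $\eps'\le\eps$. A \textbf{good path} is a smooth path $(s(r),\eps(r))$, $r\in[0,R]$, such that $s(0)=0$, $s'>0$, $\eps'\le0$, and all the pairs $(s(r)+1,\eps(r))$ are good. We put
$$
G_r=s(r)\,g_{\eps(r)}.
$$
A good path can be prolonged so that $s$ becomes as large, and $\eps$ as small, as we like. Hence it can be prolonged so that $\max(G_R,0)$ exceeds or equals any given continuous homogeneous function supported in the cone over a compact subset of $W$.

Fix a smooth convex function $\chi$ with $\chi=1$ on $(-\infty,0]$, $\chi'>0$ on $(0,\infty)$ and $\chi(y)=y$ on $[2,\infty)$. Then $\chi'$ and $\chi-y\chi'$ take values in $[0,1]$. For $\eta>0$ put $\eta_r=(1+r)\eta$, and define
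\begin{equation}\label{e:H}
H_r=\eta_r|x|^2\,\chi(y),\qquad y=\frac{G_r}{\eta_r|x|^2}
\end{equation}
on $CW$, and $H_r=\eta_r|x|^2$ elsewhere. This is a smooth homogeneous function on $\C^d\setminus0$. It equals $G_r$ where $y\ge2$, and $H_0=\eta|x|^2$.

The expression \eqref{e:H} is nondecreasing in $\eta_r$ and in $\max(G_r,0)$. Moreover
$$
\partial_rH_r=\chi'(y)\,\partial_rG_r+\eta|x|^2\big(\chi(y)-y\chi'(y)\big)>0,
$$
since the first term is positive where $G_r>0$ and the second is positive elsewhere.

\begin{lemma}\label{l:cut}
Fix a good path and let $\eta$ be sufficiently small. If $x$ is a fixed point of some $\phi^1_{H_r}$ with $\mu(x)<-d$, then $H_r=G_r$ near its trajectory. In particular $(x,s(r))$ is a deep closed orbit of $g_{\eps(r)}$ with the same index.
\end{lemma}

\begin{proof}
If not, there are counterexamples with $\eta\to0$. We may assume that $|x|=1$ and that $r$ and $x$ converge. Write $(s,\eps)$ for the limiting point of the path.

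We have $|X_{H_r}|\le C|x|$ uniformly in $\eta$, so the trajectories $x(t)$ stay in a compact subset of $\C^d\setminus0$. The function $H_r$ is conserved, and $H_r\le2\eta_r|x|^2$ where $y\le2$. A counterexample meets $\{y\le2\}$, so $H_r\to0$ along the trajectories. Since $H_r\ge\max(G_r,0)$, also $\max(G_r,0)\to0$ along them.

Next, with $\chi'$ evaluated at $y(x(t))$,
$$
\dot x=\chi'\,X_{G_r}+O(\eta),\qquad\Hess H_r\ge\chi'\,\Hess G_r.
$$
The inequality holds because $H_r$ is a convex function of the pair $(G_r,|x|^2)$, nondecreasing in the second variable, and $|x|^2$ is convex. The terms containing $\chi'$ are nonzero only over a fixed compact subset of $W$.

After passing to a subsequence, the functions $t\mapsto s(r)\int_0^t\chi'$ converge uniformly to a nondecreasing function. Call its final value $T$, so that $T\le s$. Consider the symplectic paths generated by $\chi'\Hess G_r$ along $x(t)$.

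If $T=0$, these paths converge to the constant path, whose index is $-d$. If $T>0$, the trajectories converge to a reparametrized closed orbit of $g_\eps$ of period $T$, lying in $\{g_\eps=0\}$. The paths then converge to its reparametrized linearized flow. By Definition~\ref{d:type} this orbit is not deep.

In both cases the limiting path has index at least $-d$. Monotonicity and lower semicontinuity of $\mu$ now give $\mu(x)\ge-d$ for small $\eta$, a contradiction.
\end{proof}

For the rest of this section we write
$$
\mathcal H_j(H)=\widetilde H_{dN+j}(A(H);\Z_2).
$$

\begin{lemma}\label{l:hom}
Fix a good path and let $\eta$ be sufficiently small.
\begin{enumerate}
\item Let $r$ be regular and $j<-d$. If the type is $\emptyset$, then $\mathcal H_j(H_r)=0$. If the type is $D$, then $\mathcal H_j(H_r)=0$ unless $D_m\le j\le D_m+3$ for some $m\ge1$.
\item Suppose the type is $D$. If $r_1<r_2$ are regular and $s(r_1)>\ell$, then the map $\mathcal H_{D_\ell}(H_{r_1})\to\mathcal H_{D_\ell}(H_{r_2})$ induced by inclusion is nonzero.
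\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:base}, $\mathcal H_j(H_0)=0$ for $j<0$. Apply Lemma~\ref{l:morse} starting from $r=0$, and say that a cell of dimension $dN+j$ has degree $j$. Fixed points with $\mu\ge-d$ give cells of degree at least $-d$. By Lemma~\ref{l:cut} the remaining fixed points are deep orbits, so they have $\nu=2$ and index $D_m$ or $D_m+2$. They give cells of degrees in $[D_m,D_m+3]$. This proves (i).

For (ii), the function $s(r)$ takes the value $\ell$ exactly once. At that moment the closed trajectory of index $D_\ell$ consists of fixed points of $\phi^1_{H_r}$. Indeed it lies in $\{G_r>0\}$, so $H_r=G_r$ near it for small $\eta$. It contributes a disc bundle over a circle, whose relative homology is $\Z_2$ in the degrees $D_\ell$ and $D_\ell+1$.

By Definition~\ref{d:type}, no other attachment has degree $D_\ell-1$, $D_\ell$ or $D_\ell+1$. So the homology in degrees $D_\ell-1$ and $D_\ell$ vanishes before the disc bundle is attached, and the homology in degree $D_\ell$ is $\Z_2$ just afterwards. No later cell can kill this class.
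\end{proof}

\subsection{Proof of Theorem~\ref{t:inv}}

\begin{proof}
Let $g_\eps$ and $g'_\eps$ be two exhaustions of $W$ that have types. There is nothing to prove if both types are $\emptyset$, so assume that $g'_\eps$ has type $D'$. Fix $\ell\ge1$. Objects built from $g'_\eps$ will carry a prime.

\textit{Interlacing the two families:}
Choose a good path for $g'_\eps$ on $[0,1]$ along which the first coordinate passes $\ell$ before the end. Then choose a good path for $g_\eps$ on $[0,3]$ with
$$
\max(G_2,0)\ge\max(G_1',0).
$$
Finally prolong the first path to $[0,5]$ so that
$$
\max(G_4',0)\ge\max(G_3,0).
$$
Choose $\eta$ small enough for Lemma~\ref{l:hom} to apply to both paths. The monotonicity of \eqref{e:H} gives $H_1'\le H_2$ and $H_3\le H_4'$. Pick regular values $r_1\le1$ close to $1$, $r_2\in[2,3]$ and $r_3\in[4,5]$ for the respective families. Then
$$
A(H'_{r_1})\subset A(H_{r_2})\subset A(H'_{r_3}).
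$$

\textit{Comparing degrees:}
By Lemma~\ref{l:hom}(ii) the composite inclusion is nonzero in degree $D_\ell'$. Hence $\mathcal H_{D'_\ell}(H_{r_2})\ne0$. By Lemma~\ref{l:hom}(i) the exhaustion $g_\eps$ does not have type $\emptyset$, and its type $D$ satisfies
$$
D_m\le D'_\ell\le D_m+3
$$
for some $m\ge1$.

Exchanging the roles of the two exhaustions gives $D'_{\ell'}\le D_m\le D'_{\ell'}+3$ for some $\ell'$. Then $0\le D'_\ell-D'_{\ell'}\le6$. This forces $\ell'=\ell$, and so $D_m=D'_\ell$. Thus every term of $D'$ is a term of $D$, and conversely by symmetry. Both sequences are strictly decreasing, so $D=D'$.
\end{proof}

\section{Proof of the classification results}\label{s:ell}

\subsection{Embedding prequantized ellipsoids in the sphere}

In this section $d=n+1$. Put $a_j=\pi|\zeta_j|^2$. The symplectization of $U(c)$ is
$$
SU(c)=\Big\{(\zeta,t,b)\in\C^n\times S^1\times\R\ \Big|\ b>\sum c_ja_j\Big\},
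$$
with Liouville form $b\,dt+\lambda(\zeta)$. For $m\in\Z^n$ the shear
\begin{equation}\label{e:shear}
(\zeta,t,b)\mapsto\Big(e^{2\pi im_1t}\zeta_1,\dots,e^{2\pi im_nt}\zeta_n,\ t,\ b-\sum m_ja_j\Big)
\end{equation}
preserves this form. It gives a contactomorphism $U(c)\to U(c-m)$ whenever all $m_j\le c_j$. This is the contactomorphism of \cite[Proposition 1.24]{EKP}.

Follow the shear by the map $(t,b)\mapsto\sqrt{b/\pi}\,e^{2\pi it}\in\C$. The result is the lift $SU(c)\to\C^{n+1}\setminus0$ of a contact embedding
$$
e_m\colon U(c)\to S^{2n+1}.
$$
For any coorientation preserving contact embedding $e\colon U(c)\to S^{2n+1}$, let $\kappa(e)\in\Z$ be the Maslov degree of the differential of its lift along the loop $t\mapsto(0,t,1)$. Then $\kappa(e_m)=1+\sum m_j$.

\begin{lemma}\label{l:typeU}
If $\kappa(e)\le-4$, then $e(U(c))$ has an exhaustion of type
\begin{equation}\label{e:DU}
D_\ell=2\ell\,\kappa(e)-2\sum_j\fl{\ell c_j}-d.
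\end{equation}
If $\kappa(e)\ge\sum c_j$, then it has an exhaustion of type $\emptyset$.
\end{lemma}

\begin{proof}
Transport by $e$ the exhaustion $g_\eps=b-\sum(c_j+\eps)a_j$ of $SU(c)$. Its flow translates $t$ with unit speed and rotates $\zeta_j$ with frequency $-(c_j+\eps)$. So a closed orbit of positive period has an integer period $\ell$.

For $\ell\le s$ and small $\eps$, none of the numbers $\ell(c_j+\eps)$ is an integer. Hence the orbits of period $\ell$ form the cone over the circle $\{\zeta=0\}$. They are nondegenerate and lie in $\{g_\eps>0\}$. By \eqref{e:rot}, their index in the coordinates $(\zeta,t,b)$ is
$$
-1-\sum_j\big(2\fl{\ell c_j}+1\big).
$$
As in \eqref{e:shift}, their index in $\C^d$ is therefore given by \eqref{e:DU}. If $\kappa(e)\le-4$, consecutive terms drop by at least $8$. If $\kappa(e)\ge\sum c_j$, all terms are at least $-d$.
\end{proof}

\begin{rem}
The double cover of $B^{2n}_R\times S^1$ is $U(2/R,\dots,2/R)$. For $R<2$ and $m=(1,\dots,1)$, the map $e_m$ covers the embedding into $\RP^{2n+1}$ considered in \cite{BZ}. The numbers \eqref{e:DU} then grow like $2\ell(n+1-2n/R)$. This slope is positive exactly when $R>\frac{2n}{n+1}$, which is the range in which the image contains the superheavy torus of \cite{BZ}. Here we use the opposite regime, where the slope is very negative and the individual terms are visible.
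\end{rem}

\subsection{An arithmetic lemma}

For rational points the following is a form of the terminal lemma of Morrison--Stevens \cite{MS}. We include a proof that also covers irrational points.

\begin{lemma}\label{l:arith}
Let $m\colon\R/\Z\to\Z$ be finitely supported, with $\sum_xm(x)=0$ and $\sum_xm(x)\{\ell x\}=0$ for all $\ell\ge1$. Then $m(x)=m(-x)$ for all $x$, and $m(0)=m(\frac12)=0$.
\end{lemma}

\begin{proof}
Let
$$
B(u)=-\sum_{j\ge1}\frac{\sin2\pi ju}{\pi j}.
$$
This equals $\{u\}-\frac12$ for $u\ne0$ in $\R/\Z$, and it vanishes at $0$. The hypothesis says that
\begin{equation}\label{e:saw}
\sum_xm(x)B(\ell x)=\frac12\sum_{x:\ \ell x=0}m(x)\qquad(\ell\ge1).
\end{equation}
Multiply by $e^{-2\pi i\ell y}$ and take the mean over $\ell\ge1$. On the left this may be done termwise: the partial sums of $B$ are bounded and converge uniformly away from $0$, and the sequence $\ell x$ is either periodic or equidistributed. With $m^-(x)=m(x)-m(-x)$, the mean of the left side is $-\frac1{2\pi i}S(y)$, where
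$$
S(y)=\sum_{j\ge1}\frac1j\sum_{x:\ jx=y}m^-(x).
$$
This is odd in $y$. The right side of \eqref{e:saw} is an even periodic function of $\ell$, so its mean is even in $y$. Hence both means vanish for every $y$, and the right side of \eqref{e:saw} is identically zero. Taking $\ell=1$ and $\ell=2$ gives $m(0)=m(\frac12)=0$.

Suppose $m^-\ne0$. Since its support is finite, we can choose $y$ in the support with the following property: if $x$ is in the support and $y$ is a positive multiple of $x$, then $x$ is a positive multiple of $y$.

If $y$ is irrational, such an $x$ equals $y$. Then $S(y)=m^-(y)\ne0$, a contradiction.

If $y$ has order $q$, then for every $y'$ of order $q$ only points $x$ of order $q$, and integers $j$ prime to $q$, contribute to $S(y')$. Identify the points of order $q$ with $(\Z/q)^\times$. For an odd Dirichlet character $\psi$ modulo $q$ we get
$$
0=\sum_{y'}\psi(y')S(y')=L(1,\psi)\sum_x\psi(x)m^-(x).
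$$
By Dirichlet's theorem $L(1,\psi)\ne0$, so the last sum vanishes. For even $\psi$ it vanishes because $m^-$ is odd. Thus $m^-$ is zero on all points of order $q$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ell}}

\begin{proof}
Let $\Phi\colon U(c)\to U(c')$ be a contactomorphism. Composing with $(z,t)\mapsto(\bar z,-t)$ if necessary, we may assume that it preserves the coorientation. It acts on $\pi_1=\Z$ by a sign $\pm$. So there is an integer $\kappa_0$, depending only on $\Phi$, such that
$$
\kappa(e'\circ\Phi)=\pm\kappa(e')+\kappa_0
$$
for every coorientation preserving contact embedding $e'\colon U(c')\to S^{2n+1}$.

Take $e'=e_m$ with all $m_j$ very negative. The embeddings $e'$ and $e'\circ\Phi$ have the same image. If the sign were $-$, Lemma~\ref{l:typeU} would give this image one exhaustion of type $\emptyset$ and one of another type, contradicting Theorem~\ref{t:inv}. So the sign is $+$, and both exhaustions have types of the form \eqref{e:DU}. By Theorem~\ref{t:inv} these agree, that is,
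$$
\sum_j\fl{\ell c_j}-\sum_j\fl{\ell c'_j}=\kappa_0\ell\qquad(\ell\ge1).
$$
Dividing by $\ell$ and letting $\ell\to\infty$ gives $\kappa_0=\sum c_j-\sum c_j'$. Subtracting the two identities proves (i).

For (ii), the shears \eqref{e:shear} and permutations of the coordinates give the ``if'' direction. Conversely, suppose that $U(c)$ and $U(c')$ are contactomorphic, and for $x\in\R/\Z$ let
$$
m(x)=\#\{j\mid c_j\equiv x\}-\#\{j\mid c_j'\equiv x\}.
$$
By (i), Lemma~\ref{l:arith} applies to $m$. If $m(x)>0$, then $2x\ne0$ and $m(-x)>0$. So both $x$ and $-x$ occur among the $c_j$ modulo $\Z$, and $c$ is resonant. Hence $m\le0$ when $c$ is not resonant. Since $\sum_xm(x)=0$, it follows that $m=0$.
\end{proof}

\end{document}
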